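% Claude. Autonomous unpublished manuscript
%&amstex
\input amstex\documentstyle{amsppt}
\pagewidth{12.5cm}\pageheight{19cm}\magnification\magstep1
\topmatter
\title Cells in Coxeter groups and Lorentzian polynomials\endtitle
\endtopmatter
\document
\define\RR{\bold R}
\define\ZZ{\bold Z}
\define\NN{\bold N}
\define\af{\bold a}
\define\boc{\bold c}
\define\fh{\frak h}
\define\fm{\frak m}
\define\bW{\bar W}
\define\la{\lambda}
\define\ot{\otimes}
\define\Hom{\operatorname{Hom}}
\define\Tr{\operatorname{Tr}}
\define\tr{\operatorname{tr}}
\define\Sym{\operatorname{Sym}}

\head Introduction\endhead
\subhead 0.1\endsubhead
Let $G$ be an almost simple, simply connected complex algebraic group. Let $W$ be
the affine Weyl group of dual type and $\bW$ its quotient by the translations.
The theme of \cite{L20} is that facts about the unipotent classes of $G$ should be
visible in $W$. Two indexings of these classes are recalled in
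\cite{L20, 6.3, 7.1}. One uses the two-sided cells of $W$. The other uses the set
$\bar S(\bW)$ of representations obtained by truncated induction from special
representations of finite parabolic subgroups. The dimension of a Springer fibre
appears in the first as a value of the $\af$-function, and in the second as the
degree of a space of polynomials.

In this paper we attach polynomials directly to the cells of an arbitrary Coxeter
group. They compute the $\af$-function and the order on two-sided cells. They also
have a convexity property which appears to be new even for symmetric groups.

\subhead 0.2\endsubhead
Let $(W,S)$ be any Coxeter system with $S$ finite. Let $V$ be its geometric
representation, with basis $\{\alpha_s;s\in S\}$. Let $\la,\mu\in\RR^S$, and view
$\mu$ as the linear form on $V$ with $\mu(\alpha_s)=\mu_s$. For $y\in W$ with
reduced expression $s_1\dots s_n$ we set
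$$\theta_y(\la,\mu)=\sum_{i=1}^n\la_{s_i}\,\mu(s_1\dots s_{i-1}\alpha_{s_i}).$$
For $x\in W$ and $j\in\NN$ we set
$$F_{x,j}(\la,\mu)=\sum_{y\le x}(-1)^{|y|}P_{y,x}(1)\,\theta_y(\la,\mu)^j,$$
where $P_{y,x}$ is the Kazhdan--Lusztig polynomial. We prove the following.

(a) {\it $\af(x)$ is the least $j$ such that $F_{x,j}\ne0$. For this $j$, $F_{x,j}$
is a nonzero multiple of $q_\Gamma(\la)q_{\Gamma'}(\mu)$. Here $\Gamma,\Gamma'$ are
the left cells of $x,x^{-1}$, and the polynomial $q_\Gamma$ depends only on
$\Gamma$} (Theorem 3.4).

The definition of $\af(x)$ is a maximum over $W\times W$. By contrast, (a) is a
finite formula.

(b) {\it $q_\Gamma$ is Lorentzian in the sense of \cite{BH}} (Theorem 4.2).

In particular the Goldie rank polynomials of a semisimple Lie algebra are
log-concave and satisfy the Brunn--Minkowski inequality.

(c) {\it If $W_I$ is finite, the order of vanishing of $q_\Gamma$ along the face of
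type $I$ is $\af(x_I)$, where $x_I$ is the $W_I$-component of $x\in\Gamma$. Hence,
whenever $W_{I\cap J}$ is finite,
$$\af(x_I)+\af(x_J)\le\af(x_{I\cup J})+\af(x_{I\cap J})$$}
(Theorem 5.2, Corollary 5.6).

When $W$ is finite or affine, (c) determines exactly which monomials occur in
$q_\Gamma$.

(d) {\it For $W$ irreducible, the order on two-sided cells is the inclusion order on
the ideals generated by the polynomials $q_\Gamma$} (Theorem 6.3).

(e) {\it In the setup of 0.1, the unipotent classes with the closure order form a
poset isomorphic to $\bar S(\bW)$, ordered by inclusion of the ideals that these
representations generate in the polynomial ring} (Theorem 7.2).

\subhead 0.3\endsubhead
We now describe earlier work. For a finite Weyl group, $q_\Gamma$ is Joseph's
Goldie rank polynomial, and (a) follows from \cite{J}, \cite{BV} and the theory of
special representations. Those proofs use primitive ideals. Vanishing along faces,
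as in (c), was studied for the dimension polynomials of modular representations in
\cite{ABM}. An affine analogue of the constructions of \cite{BV} is considered in
\cite{SYZ}. For symmetric groups, (d) is the known relation between Specht ideals
and the dominance order \cite{MRV}.

Our proofs rest on the Hodge theory of Soergel bimodules
\cite{EW14}, \cite{W}, \cite{EW21} and on the boundedness theorem of \cite{CH}. The
two extreme summands used in 3.3 are those by which Elias and Williamson prove
rigidity of the asymptotic category \cite{EW21}. The trace of \S2 is related to
\cite{EL}. Heidersdorf and Wenzl \cite{HW} related the $\af$-function to the order
of vanishing of a categorical dimension, for tilting modules. The passage from
Hodge--Riemann relations to Lorentzian polynomials is modelled on the treatment of
volume polynomials in \cite{BH}.

\subhead 0.4\endsubhead
We fall short of two things that one would like to know. We do not prove that every
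two-sided cell meets a finite parabolic subgroup \cite{L03, 13.12}; we only restate
this as a property of the $q_\Gamma$ in 5.7. Also, we treat only equal parameters.

\subhead 0.5. Notation\endsubhead
We write $|w|$ for the length of $w$. For $I\subset S$, $W_I$ is the subgroup
generated by $I$, and $W^I$ is the set of elements $w$ of minimal length in $wW_I$.
We write $x=x^Ix_I$ with $x^I\in W^I$, $x_I\in W_I$.

\head Contents\endhead
1. Recollections on cells.

2. A signed trace on Soergel bimodules.

3. The polynomial of a left cell.

4. Log-concavity.

5. Parabolic subgroups.

6. The order on two-sided cells.

7. Affine Weyl groups and unipotent classes.

\head 1. Recollections on cells\endhead
\subhead 1.1\endsubhead
Let $H$ be the Hecke algebra of $W$ over $\ZZ[v,v^{-1}]$, with basis $\{T_w\}$ and
relations $(T_s-v)(T_s+v^{-1})=0$. Let $c_w=\sum_{y\le w}p_{y,w}T_y$ be the
Kazhdan--Lusztig basis. We have $p_{w,w}=1$, $p_{y,w}\in v^{-1}\ZZ[v^{-1}]$ for
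$y<w$, and $p_{y,w}(1)=P_{y,w}(1)$. Write $c_xc_y=\sum_zh_{x,y,z}c_z$.

The preorders $\le_L,\le_R,\le_{LR}$ are those of \cite{L03}. Thus $h_{x,y,z}\ne0$
implies $z\le_Rx$ and $z\le_Ly$. We set
$$\af(z)=\max_{x,y}\deg h_{x,y,z},\quad\Delta(z)=-\deg p_{1,z},\quad
\Cal D=\{z;\af(z)=\Delta(z)\}.$$

\subhead 1.2\endsubhead
By \cite{EW14} the coefficients of $p_{y,w}$ and $h_{x,y,z}$ are $\ge0$. By
\cite{CH} the function $\af$ is bounded. Hence P1--P15 of \cite{L03, \S14} hold, see
\cite{L03, \S15}. We need the following consequences.

(a) $\af(z)=\af(z^{-1})\le\Delta(z)$.

(b) If $z'\le_{LR}z$ then $\af(z')\ge\af(z)$, and equality implies $z'\sim_{LR}z$.
The same holds with $L$ or $R$ in place of $LR$.

(c) Each left cell contains exactly one $d\in\Cal D$, and $d=d^{-1}$. The leading
term of $p_{1,d}$ is $v^{-\af(d)}$. If $x\sim_Rd$, the leading term of
$h_{x,x^{-1},d}$ is $v^{\af(d)}$.

(d) The $\af$-function of $W_I$ is the restriction of that of $W$.

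(e) If $x\sim_{LR}y$, there is $z$ with $z\sim_Lx$ and $z\sim_Ry$ \cite{L03, 18.4}.

\subhead 1.3\endsubhead
Let $I\subset S$ and $x\in W$. We have $x\le_Lx_I$. By \cite{G}:

(a) $c_x$ is a linear combination of elements $T_wc_u$ with $w\in W^I$, $u\in W_I$,
$u\le_Lx_I$.

The multiplication rule \cite{L03, 6.6} gives:

(b) if $t\in S$ does not occur in a reduced expression of $y$, then $c_yc_t=c_{yt}$.

\head 2. A signed trace on Soergel bimodules\endhead
\subhead 2.1\endsubhead
Let $\fh$ be the real realization of $W$ used in \cite{EW14}. It has linearly
independent roots $\alpha_s\in\fh^*$ and linearly independent coroots
$\check\alpha_s\in\fh$, with
$\langle\alpha_s,\check\alpha_t\rangle=-2\cos(\pi/m_{st})$. We identify $V$ with the
span of the roots.

For $\la\in\fh^*$, $\mu\in\fh$ set $\la_s=\langle\la,\check\alpha_s\rangle$ and
$\mu_s=\langle\alpha_s,\mu\rangle$. These coordinates take arbitrary values in
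$\RR^S$. We call $\la$ or $\mu$ {\it dominant} if all its coordinates are $>0$. From
$\la-y\la=\sum_is_1\dots s_{i-1}(\la-s_i\la)$ we get
$$\langle y\la,\mu\rangle=\langle\la,\mu\rangle-\theta_y(\la,\mu).\tag a$$
Thus $\theta_y$ is independent of the reduced expression. Making $y^{-1}$ act on
$\mu$ instead, and using the symmetry of the Cartan matrix, we get
$$\theta_y(\la,\mu)=\theta_{y^{-1}}(\mu,\la).\tag b$$

\subhead 2.2\endsubhead
Let $R=\Sym(\fh^*)$ and let $R_j$ be the space of homogeneous polynomials of degree
$j$. We place $R_j$ in degree $2j$. Let $B_x$ be the indecomposable self-dual
Soergel bimodule attached to $x$; thus $B_s=R\ot_{R^s}R(1)$. Tensor products over
$R$ are written as products, and $\Hom^n$ denotes bimodule maps of degree $n$. The
following hold by \cite{S}, \cite{EW14}.

(a) The multiplicity of $B_z(n)$ in $B_xB_y$ is the coefficient of $v^n$ in
$h_{x,y,z}$, and $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$.

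(b) $\Hom^n(B_x,B_y)=0$ for $n<0$, and $\Hom^0(B_x,B_x)=\RR$.

(c) $\Hom^\bullet(R,B_z)$ and $\Hom^\bullet(B_z,R)$ are free over $R$. For each, the
number of generators of degree $n$ is the coefficient of $v^{-n}$ in $p_{1,z}$.

(d) $\Hom^n(R,B_xB_y)$ and $\Hom^n(B_xB_y,R)$ vanish for $n<0$. For $n=0$ they have
dimension $1$ if $y=x^{-1}$, and vanish otherwise.

For a Soergel bimodule $B$, let $B^y$ be the largest quotient of $B$ on which
$bf=y(f)b$ for all $f\in R$. This is a free left $R$-module, of rank $P_{y,x}(1)$ if
$B=B_x$. If $Q$ is the fraction field of $R$, then $Q\ot_RB=\oplus_yQ\ot_RB^y$.

\subhead 2.3\endsubhead
For a bimodule endomorphism $\psi$ of $B$ we set
$$\Tr(\psi)=\sum_y(-1)^{|y|}\tr(\psi,B^y)\in R.$$
We have $\Tr(\psi\psi')=\Tr(\psi'\psi)$ for $\psi:B\to B'$, $\psi':B'\to B$.

Let $D_x=\sum_y(-1)^{|y|}P_{y,x}(1)y\in\RR[W]$. This is the image of $c_x$ under the
ring homomorphism $v\mapsto1$, $T_s\mapsto-s$. It acts on $R$ by a nonzero operator,
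since distinct automorphisms of $R$ are linearly independent.

Let $r_f$ denote right multiplication by $f\in R$. Extending scalars to $Q$, we see
that
$$\Tr(r_f,B_x)=D_x(f),\qquad
\Tr((r_{f'}\ot1)r_f,B_{x'}B_x)=D_{x'}(f'D_x(f)).\tag a$$

We define maps of degree $0$
$$\eta_s:R\to B_sB_s,\quad1\mapsto(\alpha_s\ot1\ot1+1\ot1\ot\alpha_s)/2,$$
$$\epsilon_s:B_sB_s\to R,\quad f_1\ot f\ot f_2\mapsto f_1f_2(f-s(f))/\alpha_s.$$
For a Bott--Samelson bimodule $C=B_{s_1}\dots B_{s_n}$ set
$C'=B_{s_n}\dots B_{s_1}$. Nesting the maps above gives maps $\eta_C:R\to CC'$ and
$\epsilon_C:CC'\to R$ of degree $0$.

\proclaim{Lemma 2.4} For any endomorphism $\psi$ of $C$ we have
$\Tr(\psi)=\epsilon_C(\psi\ot1)\eta_C$.
\endproclaim
We extend scalars to $Q$. Let $Q_y$ be $Q$ with the right action twisted by $y$.
Then $B_s$ becomes $Q_1\oplus Q_s$, and $\eta_s,\epsilon_s$ involve only the
summands $Q_1Q_1$ and $Q_sQ_s$. Let $u_1,u_s\in Q$ be the composites of
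$\eta_s,\epsilon_s$ through these two summands. For all $f\in R$ we have
$$u_1f+u_ss(f)=\epsilon_s(r_f\ot1)\eta_s=f-s(f).$$
Hence $u_1=1$ and $u_s=-1$.

Now $C=\oplus_eC_e$ and $C'=\oplus_eC'_e$, where $e=(e_i)$ with
$e_i\in\{1,s_i\}$. The image of $\eta_C$ lies in $\oplus_eC_eC'_e$, and
$\epsilon_C$ kills $C_eC'_{e'}$ for $e\ne e'$. The composite through $C_eC'_e$ is
$(-1)^{|e_1\dots e_n|}$. If $\psi_{ee}\in Q$ are the diagonal entries of $\psi$, the
right hand side of the lemma is therefore
$\sum_e(-1)^{|e_1\dots e_n|}\psi_{ee}=\Tr(\psi)$. The lemma is proved.

\proclaim{Lemma 2.5} Let $B$ be a direct summand of a Bott--Samelson bimodule $C$.
Let $\psi$ be an endomorphism of $B$ of degree $2j$ with $\Tr(\psi)\ne0$. Then $B$
has a summand $B_z(n)$ with $\af(z)\le j$.
\endproclaim
By 2.4, $\Tr(\psi)$ is a composite $R\to BC'\to BC'\to R$ of total degree $2j$.
Decomposing $BC'$, we find a nonzero composite $R\to B_{z_1}\to B_{z_2}\to R$ of
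total degree $2j$, where $B_{z_1},B_{z_2}$ occur in $BC'$ up to shift. By 2.2(b),(c)
and 1.2(a) we have $2j\ge\af(z_1)+\af(z_2)$. Each $z_i$ is $\le_Rz$ for some summand
$B_z(n)$ of $B$. It remains to use 1.2(b).

\proclaim{Lemma 2.6} Let $C_1,C_2$ be Bott--Samelson bimodules, let $\psi$ be an
endomorphism of $C_1C_2$, and let $f\in R$. Then
$\Tr(\psi(r_f\ot1))\in\sum_yR\,y(f)$.
\endproclaim
Let $\psi'=(1\ot\epsilon_{C_2})(\psi\ot1)(1\ot\eta_{C_2})$, an endomorphism of
$C_1$. Applying 2.4 to $C_1C_2$ and to $C_1$, we get
$$\Tr(\psi(r_f\ot1))=\Tr(\psi'r_f)=\sum_y(-1)^{|y|}\tr(\psi',C_1^y)\,y(f).$$

\head 3. The polynomial of a left cell\endhead
\subhead 3.1\endsubhead
Let $d\in\Cal D$ and $a=\af(d)$. By 1.2(c) and 2.2(c) there are nonzero maps
$\eta^d:R\to B_d$ and $\epsilon^d:B_d\to R$ of degree $a$, unique up to scalars. We
set $g_d=\epsilon^d\eta^d\in R_a$. We show:

(a) {\it $g_d(\mu)\ne0$ for every dominant $\mu\in\fh$.}

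We can assume $d\ne1$. Map $R$ to $\RR[z]$ by $\la\mapsto\langle\la,\mu\rangle z$.
Let $N=\RR[z]\ot_RB_d^1$, and let $U$ be the cokernel of the natural map
$\RR[z]\ot_R\Hom^\bullet(R,B_d)\to N$. The local hard Lefschetz theorem
\cite{W, Theorem 1.1} states that $z^j:U^{-j-1}\to U^{j-1}$ is bijective for all
$j\ge0$. Taking $j=a+1$ we get
$$N^a=z^{a+1}N^{-a-2}+\RR\eta^d.$$
The map $\epsilon^d$ induces a map $N\to\RR[z]$ of degree $a$. It kills $N^{-a-2}$
for degree reasons. The free module $B_d^1$ is dual to $\Hom^\bullet(B_d,R)$, so it
is generated in degrees $\le-a$. Hence $\epsilon^d$ is nonzero on $N^{-a}$, and so
on $N^a$. It follows that $\epsilon^d$ does not kill $\eta^d$ in $N$. This proves (a).

\subhead 3.2\endsubhead
We recall the main theorem of \cite{EW21}. Fix $x,y,z\in W$. Let $M^i$ be the
multiplicity space of $B_z(-i)$ in $B_xB_y$, defined by the perverse filtration. The
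operators $r_f\ot1$ make $M=\oplus_iM^i$ a graded $R$-module. There is a
nondegenerate symmetric form $\langle,\rangle$ on $M$, pairing $M^i$ with $M^{-i}$,
for which $\fh^*$ acts by self-adjoint operators. For dominant $\la$ and $i\ge0$:

(a) $\la^i:M^{-i}\to M^i$ is bijective;

(b) the form $\langle\xi,\la^i\xi'\rangle$ on the kernel of $\la^{i+1}$ in $M^{-i}$
is definite, of sign $(-1)^{(|x|+|y|-|z|-i)/2}$.

\proclaim{Proposition 3.3} Let $x\in W$ and $a=\af(x)$. Let $d\in\Cal D$ satisfy
$d\sim_Rx$. Then $D_x(R_j)=0$ for $j<a$. There is $\kappa\in\RR-\{0\}$ such that
$$D_x(f)=\kappa\,l_x(f)\,g_d\qquad(f\in R_a),$$
where $l_x(f)\in\RR$ is the component $B_d(a)\to B_d(-a)$ of the endomorphism
$r_f\ot1$ of $B_xB_{x^{-1}}$. Moreover $l_x(\la^a)\ne0$ for dominant $\la$.
\endproclaim
Let $C$ be the Bott--Samelson bimodule of a reduced expression of $x$. It contains
$B_x$ as a summand. By 2.3(a) and 2.4, $D_x(f)=\epsilon(r_f\ot1)\eta$, where
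$\eta:R\to B_xC'$ and $\epsilon:B_xC'\to R$ have degree $0$ and do not depend on $f$.

Decompose $C'$ into indecomposables. The operator $r_f\ot1$ preserves the resulting
decomposition of $B_xC'$. The contribution of a summand $B_z(n)$ of $C'$ involves a
map $R\to B_xB_z$ of degree $n$ and a map $B_xB_z\to R$ of degree $-n$. By 2.2(d) it
vanishes unless $n=0$ and $z=x^{-1}$. This summand occurs once. So we can replace
$C'$ by $B_{x^{-1}}$. The new maps $\eta,\epsilon$ are nonzero, since $D_x\ne0$.

By 1.2(c) and 2.2(a), each of $B_d(a)$, $B_d(-a)$ occurs exactly once in
$B_xB_{x^{-1}}$. By 2.2(d), $\eta$ is a nonzero multiple of $\eta^d$ followed by the
inclusion of $B_d(a)$. Likewise $\epsilon$ is a nonzero multiple of the projection
to $B_d(-a)$ followed by $\epsilon^d$.

Thus for $f\in R_j$ we have $D_x(f)=\kappa\,\epsilon^d\psi_f\eta^d$, where
$\kappa\ne0$ and $\psi_f$ is an endomorphism of $B_d$ of degree $2j-2a$. By 2.2(b),
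$\psi_f$ is zero for $j<a$. For $j=a$ it is the scalar $l_x(f)$. The last assertion
is 3.2(a) for $(x,x^{-1},d)$ and $i=a$. The proposition is proved.

\proclaim{Theorem 3.4} To each left cell $\Gamma$ one can attach a homogeneous
polynomial $q_\Gamma$ on $\RR^S$, of degree $\af(\Gamma)$, positive on $\RR^S_{>0}$
and equal to $1$ at $(1,\dots,1)$, so that the following holds. If $x\in\Gamma$,
$x^{-1}\in\Gamma'$ and $a=\af(x)$, then
$$F_{x,j}=0\text{ for }j<a,\qquad
F_{x,a}(\la,\mu)=\kappa_x\,q_\Gamma(\la)\,q_{\Gamma'}(\mu),$$
with $\kappa_x\in\RR-\{0\}$.
\endproclaim
By 2.1(a),
$$D_x(\la^j)(\mu)=\sum_{i=0}^j\binom ji(-1)^i\langle\la,\mu\rangle^{j-i}F_{x,i}(\la,\mu).$$
Let $d\in\Cal D\cap\Gamma'$; then $d\sim_Rx$. By 3.3 and induction on $j$, we have
$F_{x,j}=0$ for $j<a$, and
$$(-1)^aF_{x,a}(\la,\mu)=D_x(\la^a)(\mu)=\kappa\,l_x(\la^a)\,g_d(\mu).\tag a$$
By 3.1(a) and 3.3 this is nonzero for dominant $\la,\mu$.

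It follows that $g_d(\mu)$ depends only on the coordinates $\mu_s$; that is,
$g_d\in\Sym(V)$. We define $q_{\Gamma'}$ to be $g_d$, written in these coordinates
and normalized at $(1,\dots,1)$. By 2.1(b) and $P_{y,x}=P_{y^{-1},x^{-1}}$ we have
$F_{x,a}(\la,\mu)=F_{x^{-1},a}(\mu,\la)$. Applying (a) to $x^{-1}$, we see that

(b) {\it $l_x(\la^a)$ is a nonzero constant multiple of $q_\Gamma(\la)$.}

The theorem follows.

\subhead 3.5\endsubhead
Let $ht(y)=\theta_y((1,\dots,1),(1,\dots,1))$. This is the sum of the heights of the
positive roots made negative by $y^{-1}$. By 3.4, $\af(x)$ is the order of vanishing
at $t=0$ of
$$\sum_{y\le x}(-1)^{|y|}P_{y,x}(1)e^{t\,ht(y)}.$$

\head 4. Log-concavity\endhead
\subhead 4.1\endsubhead
Let $q$ be a homogeneous polynomial on $\RR^S$ with coefficients $\ge0$. It is
{\it Lorentzian} if $q$, and each of its iterated derivatives along vectors of
$\RR^S_{\ge0}$, is either zero or log-concave on $\RR^S_{>0}$. This is one of the
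equivalent definitions in \cite{BH, 2.30}. We use the following results.

(a) Suppose that a homogeneous polynomial of degree $j\ge2$ is positive on
$\RR^S_{>0}$. Then it is log-concave there if and only if its $j$-th root is concave,
and if and only if its Hessian has exactly one positive eigenvalue at each point
\cite{BH, 2.33}.

(b) Let $q\ne0$ be Lorentzian of degree $a$. Let $o(I)$ be the minimum of
$\sum_{s\in I}n_s$ over the monomials $\prod\la_s^{n_s}$ occurring in $q$. Then
$$o(I)+o(J)\le o(I\cup J)+o(I\cap J).$$
A monomial of degree $a$ occurs in $q$ if and only if $\sum_{s\in I}n_s\ge o(I)$ for
all $I$. (The support of $q$ is $M$-convex by \cite{BH, 2.25}; now use
\cite{M, Ch.4}.)

(c) Suppose that commuting self-adjoint operators of degree $2$ on a finite
dimensional graded space $M$ satisfy 3.2(a),(b) throughout an open convex cone. Then
3.2(a),(b) remain true, with the same signs, if $\la^i,\la^{i+1}$ are replaced by
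$\la_1\dots\la_i$ and $\la_0\la_1\dots\la_i$, for any $\la_0,\dots,\la_i$ in the cone
\cite{C}.

\proclaim{Theorem 4.2} For any left cell $\Gamma$, the polynomial $q_\Gamma$ is
Lorentzian.
\endproclaim
Let $x\in\Gamma$ and $a=\af(x)$. Let $d$ be as in 3.3 and let $M$ be the module of
3.2 for $(x,x^{-1},d)$. By 1.2(c), $M^i=0$ for $|i|>a$, and $M^{-a}$ is a line
$\RR\xi$. By 3.4(b), after multiplying the form on $M$ by a nonzero real number we
have $q_\Gamma(\la)=\langle\xi,\la^a\xi\rangle$.

By 4.1(c), $\langle\xi,\la_1\dots\la_a\xi\rangle>0$ for dominant $\la_1,\dots,\la_a$.
Passing to the limit, we see that the coefficients of $q_\Gamma$ are $\ge0$.

Assume that $a\ge2$. Consider the form
$(\zeta,\zeta')=\langle\zeta,\la_3\dots\la_a\zeta'\rangle$ on $M^{-a+2}$. It is
positive on $\la_2\xi$. By 4.1(c) it is negative definite on the kernel of
$\la_2\la_3\dots\la_a$, which is a hyperplane because $\dim M^a=1$. Hence it has
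exactly one positive eigenvalue. The same is true of its pullback under
$\la\mapsto\la\xi$.

Up to positive factors, these pullbacks include the Hessians, at dominant points, of
all iterated derivatives of $q_\Gamma$ of degree $\ge2$ along dominant vectors. By
4.1(a) these derivatives are log-concave. The same is clear for derivatives of degree
$\le1$. Passing to the limit gives the assertion for vectors in $\RR^S_{\ge0}$. The
theorem is proved.

\subhead 4.3\endsubhead
In particular, if $a=\af(\Gamma)>0$ and $\la,\la'\in\RR^S_{\ge0}$, then
$$q_\Gamma(\la+\la')^{1/a}\ge q_\Gamma(\la)^{1/a}+q_\Gamma(\la')^{1/a}.$$

Assume that $W$ is the Weyl group of a complex semisimple Lie algebra. By
\cite{J, 5.1} and the Kazhdan--Lusztig character formula, the Goldie rank polynomials
of the primitive ideals with regular integral central character are constant
multiples of the functions $\la\mapsto F_{x,\af(x)}(\la,\mu)$, with $\mu$ a fixed
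dominant element. Here the coordinates may have to be rescaled by positive numbers,
which preserves the Lorentzian property. Thus {\it Goldie rank polynomials are
Lorentzian in the coordinates given by the simple coroots.}

\head 5. Parabolic subgroups\endhead
\subhead 5.1\endsubhead
Let $x\in\Gamma$ and $a=\af(x)$. For $I\subset S$ let $o(I)$ be as in 4.1(b), with
$q=q_\Gamma$. This is the order of vanishing of $q_\Gamma$ along
$\{\la;\la_s=0\text{ for all }s\in I\}$.

\proclaim{Theorem 5.2} We have $o(I)\ge\af(x_I)$. Equality holds if $W_I$ is finite.
\endproclaim
The proof is given in 5.3--5.5. We set $k=\af(x_I)$, so that $k\le a$.

\subhead 5.3\endsubhead
Choose $\varpi_s\in\fh^*$ with $\langle\varpi_s,\check\alpha_t\rangle=\delta_{st}$.
Let $f=\prod\varpi_s^{n_s}\in R_a$. By 3.4(b), the coefficient of $\prod\la_s^{n_s}$
in $q_\Gamma$ is a nonzero multiple of $l_x(f)$.

Assume that $\sum_{s\in I}n_s<k$. Then $f=f_1f_2$, where $f_1$ is $W_I$-invariant and
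$f_2\in R_j$ with $j<k$. For $u\in W_I$ with $u\le_Lx_I$ we have $\af(u)\ge k$. Hence
$D_u(f)=f_1D_u(f_2)=0$ by 3.3. By 1.3(a) we get $D_x(f)=0$, so $l_x(f)=0$. This
proves that $o(I)\ge k$.

\subhead 5.4\endsubhead
We now assume that $W_I$ is finite. We can also assume that $m=a-k$ is $>0$. Let $W'$
be the Coxeter group generated by $S$ and new reflections $t_1,\dots,t_m$. Each $t_i$
commutes with the other $t_j$ and with $I$, and $t_is$ has infinite order for
$s\in S-I$. Let $\tau=t_1\dots t_m$. We show:

(a) {\it In $W'$ we have $\af(x\tau)\le a$.}

We extend scalars in all Hecke algebras to $\RR(v)$. Let $\Cal O\subset\RR(v)$ be the
local ring at $v=\infty$ and let $\fm=v^{-1}\Cal O$. Let $\Lambda_I,\Lambda$ be the
$\Cal O$-spans of the $T_z$ with $z$ in $W_I$, $W$ respectively. They are also spanned
by the corresponding $c_z$, and $c_z\equiv T_z$ modulo $\fm$. Let $h\mapsto h^\flat$
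be the antiautomorphism $T_z\mapsto T_{z^{-1}}$.

The elements $c_u$ with $u\in W_I$, $\af(u)>k$ span a $\flat$-stable two-sided ideal
in the semisimple Hecke algebra of $W_I$. This ideal is generated by $1-e$, where
$e=e^\flat$ is a central idempotent. Multiplication by $1-e$ is the orthogonal
projection onto it, for the form in which the $T_u$ are orthonormal. The Gram matrix
of the $c_u$ is the identity modulo $\fm$. Hence
$$c_ue=0\text{ if }\af(u)>k,\qquad
c_ue\in c_u+\fm\Lambda_I\text{ if }\af(u)\le k.$$
Since $\Lambda=\oplus_{w\in W^I}T_w\Lambda_I$ and $c_x\equiv T_{x^I}c_{x_I}$ modulo
$\fm\Lambda$, we deduce
$$c_xe\in c_x+\fm\Lambda.\tag b$$
From $c_uc_{u'}e=\sum_{\af(u'')\le k}h_{u,u',u''}c_{u''}e$ we deduce
$$\Lambda_I\Lambda_Ie\subset v^k\Lambda_I.\tag c$$

Let $d\in\Cal D$ satisfy $d\sim_Rx$. For $h$ in the Hecke algebra of $W'$, let
$\gamma(h)$ be the coefficient of $c_d$ when $h$ is written in the basis $\{c_z\}$. We
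have $\gamma(T_z)\in\fm$ for $z\ne d$. We also have
$c_\tau=\sum_{\sigma\le\tau}v^{|\sigma|-m}T_\sigma$. We compute
$\gamma(c_xec_\tau c_{x^{-1}})$ term by term.

Let $\sigma=1$. We have $h_{z,x^{-1},d}\in v^a\Cal O$ for all $z$. So (b) and 1.2(c)
give
$$v^{-m}\gamma(c_xec_{x^{-1}})\in v^{a-m}(1+\fm)=v^k(1+\fm).$$

Let $\sigma\ne1$. Write $c_x=\sum_{w\in W^I}T_wb_w$ with $b_w\in\Lambda_I$. Since
$T_\sigma$ commutes with the Hecke algebra of $W_I$, we have
$$c_xeT_\sigma c_{x^{-1}}
=\sum_{w,w'\in W^I}T_wT_\sigma(b_wb_{w'}^\flat e)T_{w'{}^{-1}}.$$
The element $\sigma$ has minimal length in $W\sigma W$, and
$S\cap\sigma S\sigma=I$. By the standard description of double cosets, lengths
therefore add in the product $w\sigma uw'{}^{-1}$ for any $u\in W_I$. This product is
not in $W$. Using (c), we get $\gamma(c_xeT_\sigma c_{x^{-1}})\in v^k\fm$.

We see that $\gamma(c_xec_\tau c_{x^{-1}})\ne0$.

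Let $\Cal J$ be the span of the $c_z$ with $z\in W'$, $\af(z)>a$. It is a two-sided
ideal, and $\gamma(\Cal J)=0$. For $u\in W_I$ with $\af(u)>k$ we have
$c_uc_\tau=c_{u\tau}$ and $\af(u\tau)=\af(u)+m>a$, by 1.3(b) and 1.2(d). Thus
$(1-e)c_\tau\in\Cal J$, and so $\gamma(c_xc_\tau c_{x^{-1}})\ne0$. Hence
$c_{x\tau}=c_xc_\tau$ is not in $\Cal J$. This proves (a).

\subhead 5.5\endsubhead
We apply 3.4 and 5.4(a) to $W'$, with its own realization. The operator
$D_{x\tau}=D_x\prod_i(1-t_i)$ is nonzero on the polynomials of some degree $\le a$.
The image of $\prod_i(1-t_i)$ consists of multiples of
$\alpha_{t_1}\dots\alpha_{t_m}$, and $D_x$ kills the polynomials of degree $<a$.
Hence
$$D_x(\alpha_{t_1}\dots\alpha_{t_m}\la_1\dots\la_k)\ne0$$
for some linear forms $\la_1,\dots,\la_k$.

The function $F_{x,a}$ is the same for $W'$ as for $W$, and involves only the
coordinates indexed by $S$. By 3.4(a), the polarization of $q_\Gamma$ is therefore
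nonzero at $(\alpha_{t_1},\dots,\alpha_{t_m},\la_1,\dots,\la_k)$. The coordinates of
$\alpha_{t_i}$ indexed by $I$ are zero. So $q_\Gamma$ contains a monomial of degree
$\le k$ in the variables indexed by $I$. This completes the proof of 5.2.

\proclaim{Corollary 5.6} (a) Let $x\in W$ and $I,J\subset S$, with $W_{I\cap J}$
finite. Then
$$\af(x_I)+\af(x_J)\le\af(x_{I\cup J})+\af(x_{I\cap J}).$$

(b) Assume that $W_I$ is finite for all $I\ne S$, and let $x\in\Gamma$. A monomial
$\prod\la_s^{n_s}$ of degree $\af(x)$ occurs in $q_\Gamma$ if and only if
$\sum_{s\in I}n_s\ge\af(x_I)$ for all $I$.
\endproclaim
To prove (a), we can replace $W,x$ by $W_{I\cup J},x_{I\cup J}$, by 1.2(d). Then
$o(I\cup J)=\af(x)$. Now both assertions follow from 4.1(b), 4.2 and 5.2.

\subhead 5.7\endsubhead
Let $W_I$ be finite. By 5.2 and 1.2(b), $q_\Gamma$ involves only the variables indexed
by $I$ if and only if $\Gamma$ meets $W_I$. Thus a two-sided cell meets a finite
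parabolic subgroup precisely when one of its polynomials has this form for some such
$I$.

\head 6. The order on two-sided cells\endhead
\subhead 6.1\endsubhead
In this section $W$ is irreducible. Let $\boc$ be a two-sided cell and let
$a=\af(\boc)$. Let $E_\boc\subset\Sym^a(V)$ be the span of the $g_d$ with
$d\in\Cal D\cap\boc$. Equivalently, it is the span of the $q_\Gamma$ with
$\Gamma\subset\boc$, evaluated at the simple roots.

The $D_z$ with $z\le_{LR}\boc$ span a two-sided ideal $\Cal I_\boc$ of $\RR[W]$. By 3.3
and 1.2(b) we have $E_\boc=\Cal I_\boc R_a$. In particular $E_\boc$ is $W$-stable.

\proclaim{Lemma 6.2} There are $x\in\boc$ and $f\in E_\boc$ with $D_x(f)\ne0$.
\endproclaim
It is enough to show that $\Cal I_\boc^2R_a\ne0$.

Assume first that $W$ is finite or affine. Then $\boc$ contains an element $u_0$ of a
finite $W_J$; in the affine case this is \cite{L89, 4.8(d)}. The $D_u$ with $u\in W_J$,
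$u\le_{LR}u_0$ in $W_J$ span an ideal $\Cal I'$ of the semisimple algebra $\RR[W_J]$.
We have $\Cal I'{}^2R_a=\Cal I'R_a\ne0$, and $\Cal I'\subset\Cal I_\boc$.

Assume now that $W$ is not affine. Then the radical of the invariant form on $V$
contains no nonzero vector with coefficients $\ge0$. By linear duality, $V$ contains a
dominant $\la$, and the span of the coroots contains a dominant $\mu$. For $x\in\boc$
we have $D_x(\la^a)(\mu)\ne0$ by 3.4. Hence $\Cal I_\boc$ acts nontrivially on
$\Sym^a(V_0)$, where $V_0$ is the quotient of $V$ by the radical.

The $W$-module $V_0$ is irreducible. By Chevalley's theorem on tensor products in
characteristic $0$, $\Sym^a(V_0)$ is semisimple. Hence $\Cal I_\boc^2$ also acts
nontrivially on it. The lemma is proved.

\proclaim{Theorem 6.3} Let $\boc,\boc'$ be two-sided cells. We have
$\boc'\le_{LR}\boc$ if and only if $E_{\boc'}\subset\Sym(V)E_\boc$.

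If $W$ is affine and $\delta$ spans the radical of $V$, these conditions are also
equivalent to $E_{\boc'}\subset\Sym(V)E_\boc+\Sym(V)\delta$.
\endproclaim
Assume that $\boc'\le_{LR}\boc$. Choose $x,f$ as in 6.2, and $d$ as in 3.3. Then
$l_x(f)\ne0$. So the identity of $B_d$ factors through the endomorphism $r_f\ot1$ of
$B_xB_{x^{-1}}$.

Let $x'\in\boc'$. Up to shift, $B_{x'}$ is a summand of $CB_d\tilde C$ for some
Bott--Samelson bimodules $C,\tilde C$. Hence there are Bott--Samelson bimodules
$C_1,C_2$ and maps $\iota:B_{x'}\to C_1C_2$, $\rho:C_1C_2\to B_{x'}$ with
$\rho(r_f\ot1)\iota=1$. For any $f'\in R$ we get
$$D_{x'}(f')=\Tr(r_{f'}\rho(r_f\ot1)\iota)=\Tr(\iota r_{f'}\rho(r_f\ot1)).$$
By 2.6 this lies in $\sum_yR\,y(f)\subset RE_\boc$. Thus $E_{\boc'}\subset RE_\boc$.
Since $R$ is a polynomial ring over $\Sym(V)$, we deduce
$E_{\boc'}\subset\Sym(V)E_\boc$.

Conversely, assume that $E_{\boc'}\subset\Sym(V)E_\boc+\Sym(V)\delta$, where we set
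$\delta=0$ if $W$ is not affine. Let $a'=\af(\boc')$. By 6.2 there is $x'\in\boc'$ with
$D_{x'}(E_{\boc'})\ne0$. Since $\delta$ is $W$-invariant, 3.3 gives
$D_{x'}(\delta R_{a'-1})=0$. Hence
$$D_{x'}(f'D_x(f))\ne0$$
for some $x\in\boc$ and some homogeneous $f,f'$ with $ff'\in R_{a'}$.

By 2.3(a) and 2.5, $B_{x'}B_x$ has a summand $B_z(n)$ with $\af(z)\le a'$. We have
$z\le_Rx'$ and $z\le_Lx$. By 1.2(b), $z\in\boc'$. Hence $\boc'\le_{LR}\boc$. The
theorem is proved.

\head 7. Affine Weyl groups and unipotent classes\endhead
\subhead 7.1\endsubhead
We return to the setup of 0.1. Then $\bar V=V/\RR\delta$ is the reflection
representation of $\bW$.

We recall some standard facts, see \cite{GP, 5.2, 6.5}. Let $J\ne S$, and let $V_J$ be
the span of $\{\alpha_s;s\in J\}$. An irreducible representation of $W_J$ attached to
a two-sided cell with $\af$-value $a$ does not occur in $\Sym^j(V_J)$ for $j<a$. It
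occurs in $\Sym^a(V_J)$ only if it is the special representation $E$ of that cell, and
$E$ occurs there exactly once.

The image of this copy of $E$ in $\Sym^a(\bar V)$ generates an irreducible
$\bW$-module $j_{W_J}^{\bW}(E)$. This module occurs once in degree $a$ and in no lower
degree. The modules so obtained form the set $\bar S(\bW)$ of \cite{L20, 3.2}. For
$E'\in\bar S(\bW)$, let $\frak a(E')$ be the ideal of $\Sym(\bar V)$ generated by the
copy of $E'$ in lowest degree.

Let $\zeta$ be Lusztig's bijection from two-sided cells to unipotent classes of $G$
\cite{L89}. By \cite{B, Theorem 4}, we have $\boc'\le_{LR}\boc$ if and only if
$\zeta(\boc')$ lies in the closure of $\zeta(\boc)$. Let $\bar E_\boc$ be the image of
$E_\boc$ in $\Sym(\bar V)$.

\proclaim{Theorem 7.2} The map $\boc\mapsto\bar E_\boc$ is a bijection from the set of
two-sided cells of $W$ onto $\bar S(\bW)$. The class $\zeta(\boc')$ lies in the closure
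of $\zeta(\boc)$ if and only if
$\frak a(\bar E_{\boc'})\subset\frak a(\bar E_\boc)$.
\endproclaim
Let $J\ne S$ and $u_0\in\boc\cap W_J$. Let $a=\af(\boc)$, and let $\Cal I'$ be as in the
proof of 6.2. The space $\Cal I'R_a$ is spanned by polynomials $g_d$ with $d\in W_J$, so
it lies in $\Sym^a(V_J)$. The algebra $\Cal I'$ has a unit, which acts as the identity
on this space. The $D_u$ with $\af(u)>a$ kill it. Hence its constituents are attached to
the cell of $u_0$ in $W_J$. By 7.1, $\Cal I'R_a$ is the special representation $E$ of
that cell.

Choose $f\in E$ and $u\in\boc\cap W_J$ with $D_u(f)\ne0$. Let $d\in\Cal D\cap\boc$. By
1.2(e) there is $x$ with $x\sim_Lu$ and $x\sim_Rd$. By 3.4(b), $l_x$ and $l_u$ are
proportional. So $D_x(f)$ is a nonzero multiple of $g_d$. Thus $E$ generates the
$W$-module $E_\boc$, and $\bar E_\boc=j_{W_J}^{\bW}(E)$.

Every $\boc$ meets some $W_J$ with $J\ne S$, and every pair $(J,E)$ arises from some
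$\boc$. So our map is well defined and surjective. By 6.3,
$\frak a(\bar E_{\boc'})\subset\frak a(\bar E_\boc)$ is equivalent to
$\boc'\le_{LR}\boc$. This gives the injectivity and, with 7.1, the last assertion.

\widestnumber\key{EW21}
\Refs
\ref\key{ABM}\by R. Anno, R. Bezrukavnikov and I. Mirkovi\'c\paper Stability conditions
for Slodowy slices and real variations of stability\jour Mosc. Math. J.\vol15\yr2015\endref
\ref\key{BV}\by D. Barbasch and D. Vogan\paper Primitive ideals and orbital integrals in
complex classical groups\jour Math. Ann.\vol259\yr1982\moreref\paper Primitive ideals and
orbital integrals in complex exceptional groups\jour J. Algebra\vol80\yr1983\endref
\ref\key{B}\by R. Bezrukavnikov\paper Perverse sheaves on affine flags and nilpotent cone
of the Langlands dual group\jour Israel J. Math.\vol170\yr2009\endref
\ref\key{BH}\by P. Br\"and\'en and J. Huh\paper Lorentzian polynomials\jour Ann. of
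Math.\vol192\yr2020\endref
\ref\key{C}\by E. Cattani\paper Mixed Lefschetz theorems and Hodge--Riemann bilinear
relations\jour Int. Math. Res. Not.\yr2008\endref
\ref\key{CH}\by X. Chen and H. Hu\paper Boundedness of Lusztig's $a$-function for Coxeter
groups of finite rank\jour arXiv:2503.06432\endref
\ref\key{EL}\by B. Elias and A. Lauda\paper Trace decategorification of the Hecke
category\jour J. Algebra\vol449\yr2016\endref
\ref\key{EW14}\by B. Elias and G. Williamson\paper The Hodge theory of Soergel
bimodules\jour Ann. of Math.\vol180\yr2014\endref
\ref\key{EW21}\by B. Elias and G. Williamson\paper Relative hard Lefschetz for Soergel
bimodules\jour J. Eur. Math. Soc.\vol23\yr2021\endref
\ref\key{G}\by M. Geck\paper On the induction of Kazhdan--Lusztig cells\jour Bull. London
Math. Soc.\vol35\yr2003\endref
\ref\key{GP}\by M. Geck and G. Pfeiffer\book Characters of finite Coxeter groups and
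Iwahori--Hecke algebras\publ Oxford Univ. Press\yr2000\endref
\ref\key{HW}\by T. Heidersdorf and H. Wenzl\paper Generalized negligible morphisms and
their tensor ideals\jour Selecta Math.\vol28\yr2022\endref
\ref\key{J}\by A. Joseph\paper Goldie rank in the enveloping algebra of a semisimple Lie
algebra, II\jour J. Algebra\vol65\yr1980\endref
\ref\key{L89}\by G. Lusztig\paper Cells in affine Weyl groups, IV\jour J. Fac. Sci. Univ.
Tokyo\vol36\yr1989\endref
\ref\key{L03}\by G. Lusztig\book Hecke algebras with unequal parameters\bookinfo CRM
Monograph Ser. 18\publ Amer. Math. Soc.\yr2003\endref
\ref\key{L20}\by G. Lusztig\paper Unipotent blocks and weighted affine Weyl
groups\jour arXiv:2010.02095\endref
\ref\key{MRV}\by P. Moustrou, C. Riener and H. Verdure\paper Symmetric ideals, Specht
polynomials and solutions to symmetric systems of equations\jour J. Symbolic
Comput.\vol107\yr2021\endref
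\ref\key{M}\by K. Murota\book Discrete convex analysis\publ SIAM\yr2003\endref
\ref\key{SYZ}\by P. Shan, W. Yan and Q. Zhao\paper Affine vertex algebras and an affine
analog of Barbasch--Vogan's construction\jour arXiv:2608.00428\endref
\ref\key{S}\by W. Soergel\paper Kazhdan--Lusztig-Polynome und unzerlegbare Bimoduln
\"uber Polynomringen\jour J. Inst. Math. Jussieu\vol6\yr2007\endref
\ref\key{W}\by G. Williamson\paper Local Hodge theory of Soergel bimodules\jour Acta
Math.\vol217\yr2016\endref
\endRefs
\enddocument
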